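\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\bN}{\beta_{\mathrm N}}
\newcommand{\gap}{\mbox{\scshape Quenched}}

\begin{document}

\title{The Complexity of Random-Bond Ising Models below the Nishimori Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study the Ising model on an arbitrary graph whose couplings are drawn independently from a fixed law. The model is tractable when all couplings are ferromagnetic, and NP-hard when an adversary chooses their signs. We prove that the hardness survives when the signs are random, however strongly they are biased towards ferromagnetism. For $\pm1$ couplings with any bias $p\in(1/2,1)$, and for Gaussian couplings with any positive mean, it is NP-hard to approximate the free energy per vertex of a bounded degree graph at every temperature strictly below the Nishimori temperature, including zero. The hardness holds for typical disorder, and it extends to sampling and to finding near-ground states. The range of temperatures cannot be extended to the Nishimori temperature itself unless the polynomial hierarchy collapses.
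\end{abstract}

\section{Introduction}

The random-bond Ising model is a basic model of disordered magnets and of inference from noisy pairwise measurements. An instance consists of a simple graph $G=(V,E)$ with $N$ vertices and a vector of couplings $J\in\mathbb{R}^E$. A configuration $\sigma\in\{\pm1\}^V$ has value $H_J(\sigma)=\sum_{uv\in E}J_{uv}\sigma_u\sigma_v$. At inverse temperature $0<\beta<\infty$, the \emph{Gibbs measure} is proportional to $e^{\beta H_J(\sigma)}$. Up to sign, the \emph{free energy} and the \emph{ground state energy} are
\[
\Phi_\beta(G,J)=\frac1\beta\ln\sum_{\sigma}e^{\beta H_J(\sigma)},
\qquad
\Phi_\infty(G,J)=\max_\sigma H_J(\sigma).
\]
The couplings are independent samples from a fixed law $\mu$, and the \emph{quenched free energy} is $F_{\mu,\beta}(G)=\E\,\Phi_\beta(G,J)$. On bounded degree graphs $\Phi_\beta(G,J)$ is concentrated around this mean. We write $\gap(\mu,\beta,\Delta,\eps)$ for the following promise problem: given a graph $G$ of maximum degree at most $\Delta$ and a rational $t$, decide whether $F_{\mu,\beta}(G)\ge t+\eps N$ or $F_{\mu,\beta}(G)\le t$.

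For couplings chosen in the worst case the picture is classical. Jerrum and Sinclair gave an FPRAS for the partition function when all couplings are non-negative~\cite{JS93}, and Barahona proved that finding a ground state is NP-hard when both signs are allowed~\cite{Bar82}. Hardness proofs of this kind put a prescribed sign on every edge, and random couplings follow the prescription with exponentially small probability. They leave open whether the model is hard for \emph{typical} disorder.

If $\mu$ has negative mean, there is an easy way around the difficulty, since many parallel connections behave like one anti-ferromagnetic edge. The standard laws, however, are biased in the other direction, and for them the same averaging produces a ferromagnet. To our knowledge, no NP-hardness of approximation under typical disorder was known for these laws, at any temperature and on any class of graphs.

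The standard laws come with a distinguished temperature. We call $\mu\ne\delta_0$ a \emph{Nishimori law with parameter} $\bN\in(0,\infty)$ if, conditioned on $\abs J=x>0$, a sample $J$ is negative with probability $1/(1+e^{2\bN x})$. The two main examples are
\begin{itemize}
\item the $\pm J$ model, where $J\in\{\pm1\}$, $\Prob(J=1)=p\in(\frac12,1)$ and $\bN=\frac12\ln\frac p{1-p}$;
\item the Gaussian model with mean $J_0>0$ and variance $v$, where $\bN=J_0/v$.
\end{itemize}
The curve $\beta=\bN$ is the \emph{Nishimori line}~\cite{Nis81}. On it, the Gibbs measure is the Bayesian posterior of hidden spins given noisy observations of the edges~\cite{Iba99}. Our main result is that the problem is hard in the whole low temperature region bounded by this line.

\begin{theorem}\label{thm:main}
Let $\mu$ be a Nishimori law with parameter $\bN$ and finite third moment. For every $\beta\in(\bN,\infty]$ there are $\Delta$ and $\eps>0$ such that $\gap(\mu,\beta,\Delta,\eps)$ is NP-hard.
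\end{theorem}

The inequality $\beta>\bN$ has to be strict.

\begin{theorem}\label{thm:line}
Let $\mu$ be a Nishimori law with parameter $\bN$ and finite mean. For all $\Delta$ and $\eps>0$, the problem $\gap(\mu,\bN,\Delta,\eps)$ is in $\mathrm{AM}\cap\mathrm{coAM}$. Hence it is not NP-hard unless the polynomial hierarchy collapses.
\end{theorem}

Throughout, NP-hardness refers to deterministic many-one reductions. Theorem~\ref{thm:main} is a case of a criterion for general laws (Theorem~\ref{thm:general}). At zero temperature the criterion covers every law with finite third moment that is neither symmetric nor supported on $[0,\infty)$.

The reduction outputs only a graph, so it also applies to algorithms that see the couplings and may fail on a constant fraction of them. Unless $\mathrm{NP}=\mathrm{RP}$, such algorithms cannot approximate the free energy, find near-ground states, or sample from the Gibbs measure in the range of Theorem~\ref{thm:main}. This is proved in Appendix~\ref{app:typical}. For example, take a planted system of equations $x_ux_v=b_{uv}$ on a worst-case bounded degree graph, and flip each right-hand side independently with probability $\eta$. For every $\eta\in(0,\frac12)$, the maximum likelihood objective has no polynomial-time approximation scheme that works for most outcomes of the noise, unless $\mathrm{NP}=\mathrm{RP}$.

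The proof has two parts. First, we encode Max-Cut using only ferromagnetic edges and strong edges of \emph{uncontrolled} sign. We take a bipartite double cover with ferromagnetic edges and join the two copies of each vertex by a strong edge. Whatever signs the strong edges receive, the system splits exactly into a ferromagnet on the vertices with positive sign and an anti-ferromagnet on those with negative sign. A blow-up ensures that the second part contains the Max-Cut instance.

Second, we build both kinds of edges out of i.i.d.\ couplings. Here decay of correlations along a path is used as a construction tool. Let $\tau=\tanh(\beta J)$. Roughly speaking, each additional edge of a path multiplies the mean of its effective coupling by $\E\tau$ and the variance by $\E\tau^2$. Putting paths in parallel multiplies the mean and the variance by the same number. Many short paths therefore give a reliable ferromagnetic edge. If $\abs{\E\tau}<\E\tau^2$, then long paths lose their bias faster than their variance, and a suitable number of them gives a strong edge with an almost unbiased sign. For a Nishimori law, this inequality says exactly that $\beta>\bN$.

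Two cases are not settled here. One is the region $\beta<\bN$, for which we prove neither hardness nor an analogue of Theorem~\ref{thm:line}. The other is that of exactly symmetric laws, such as $p=\frac12$, where no gadget has a preferred sign. We also note that our degree bound $\Delta$ is a large constant depending on $\mu$ and $\beta$, and that our results say nothing about a fixed lattice.

\subsection{Related works}

With deterministic anti-ferromagnetic couplings, approximation is NP-hard in the non-uniqueness region~\cite{SS14,GSV16}. With random couplings, Gamarnik and K{\i}z{\i}lda\u{g} proved average-case hardness of computing the Sherrington--Kirkpatrick partition function \emph{exactly}~\cite{GK21}. Lower bounds for approximate optimization and sampling in random spin systems are known against restricted classes of stable algorithms~\cite{HS21,AMS22,HPP25}.

The combination of a worst-case graph with independent disorder was studied for random \emph{fields} by Helmuth, Lee, Perkins, Ravichandran and Wu, who gave algorithms for large variance~\cite{HLPRW}. For correlation clustering on arbitrary graphs with semi-random noise, Makarychev, Makarychev and Vijayaraghavan achieve cost $(1+\delta)\mathrm{OPT}+O_\delta(N\log^3N)$~\cite{MMV15}. The closest hardness results are those of Bennett, Reichman and Shinkar~\cite{BRS19}, who show that several problems stay NP-hard after random deletions. We use blow-ups for the same purpose as they do.

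Stretching and thickening of edges are standard tools~\cite{JVW90,GJ08}. Pei recently used series-parallel gadgets with i.i.d.\ couplings to exhibit reentrance below the Nishimori point~\cite{Pei26}. Flipping one side of a bipartite graph to exchange ferromagnetic and anti-ferromagnetic edges is also standard. This device, and the use of correlation decay to control the error of a gadget, both appear in the work of Liu, Lu and Zhang on deterministic two-spin systems~\cite{LLZ14}. The entropy identity behind Theorem~\ref{thm:line} goes back to Nishimori~\cite{Nis86}.

\section{Ferromagnetic Links and Random Rungs}

In this section we allow two different coupling laws, one almost deterministic and positive, the other large in absolute value. We show that the expected ground state energy of such a system determines the maximum cut of a given graph up to a small error.

\subsection{Max-Cut on Bounded Degree Graphs}

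For a graph $Q$ with $n$ vertices and $m$ edges, let
\[
A(Q)=\max_{x\in\{\pm1\}^{V(Q)}}\sum_{uv\in E(Q)}(-x_ux_v)=2\,\mathrm{maxcut}(Q)-m .
\]
We start from the gap version of bounded degree Max-Cut.

\begin{theorem}[\cite{PY91,ALMSS98}]\label{thm:maxcut}
There are constants $d$ and $\gamma>0$ for which the following is NP-hard. Given a graph $Q$ with $n$ vertices and maximum degree at most $d$, and an integer $0\le k\le dn$, decide whether $A(Q)\ge k+\gamma n$ or $A(Q)\le k$.
\end{theorem}

\subsection{The Reduction}

For an integer $M\ge1$, define a graph $B=B_M(Q)$ with vertices $u_i$ and $u_i'$ for $u\in V(Q)$ and $i\in[M]$. It has two kinds of edges:
\begin{itemize}
\item a \emph{rung} $u_iu_i'$ for every $u$ and $i$;
\item two \emph{links} $u_iv_j'$ and $u_i'v_j$ for every edge $uv$ of $Q$ and all $i,j\in[M]$.
\end{itemize}
There are $2Mn$ vertices, $Mn$ rungs and $2M^2m\le dM^2n$ links. Every vertex lies on one rung and on at most $dM$ links.

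\begin{lemma}\label{lem:reduction}
Let $w,\delta>0$ and $R=dMw$. Let $X$ and $Y$ be integrable random variables with
\[
\E\abs{X-w}\le\delta w,\qquad \Prob(\abs Y<R)\le\delta,
\]
and put $\theta=\Prob(Y<0)$. Let $K$ be independent couplings on $B$, distributed as $X$ on links and as $Y$ on rungs. Then $\E\,\Phi_\infty(B,K)$ differs from
\[
Mn\,\E\max\{\abs Y,R\}+2wM^2\left((1-\theta)^2m+\theta^2A(Q)\right)
\]
by at most $dwM^2n\,(2\delta+M^{-1/2})$.
\end{lemma}

\begin{proof}
Let $\eta_{u,i}=-1$ if the coupling of the rung $u_iu_i'$ is negative, and $\eta_{u,i}=1$ otherwise. Define $\tilde K_e=w$ on links, and $\tilde K_e=\eta_{u,i}\max\{\abs{K_e},R\}$ on the rung $e=u_iu_i'$. Since $\Phi_\infty$ is $1$-Lipschitz in each coupling,
\begin{equation}\label{eq:round}
\E\abs{\Phi_\infty(B,K)-\Phi_\infty(B,\tilde K)}\le dM^2n\cdot\delta w+Mn\cdot\delta R=2\delta dwM^2n .
\end{equation}

We now compute $\Phi_\infty(B,\tilde K)$. Suppose a configuration has $\sigma(u_i')\ne\eta_{u,i}\sigma(u_i)$. Flipping $u_i'$ gains at least $2R$ on its rung, loses at most $2dMw=2R$ on its links, and affects no other rung. So we may restrict the maximum to configurations with $\sigma(u_i')=\eta_{u,i}\sigma(u_i)$ for all $u$ and $i$.

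In such a configuration the rungs contribute the sum of their absolute couplings. The links $u_iv_j'$ and $u_i'v_j$ together contribute
\[
w\,(\eta_{u,i}+\eta_{v,j})\,\sigma(u_i)\sigma(v_j),
\]
which vanishes when the two rungs have different signs. Let $y_u^+$ and $y_u^-$ be the sums of $\sigma(u_i)$ over the indices $i$ with $\eta_{u,i}=1$ and $\eta_{u,i}=-1$ respectively. The total contribution of the links is
\[
2w\sum_{uv\in E(Q)}y_u^+y_v^+\;-\;2w\sum_{uv\in E(Q)}y_u^-y_v^- .
\]
The two sums involve disjoint sets of spins, so they can be optimized separately. Let $q_u$ be the number of indices $i$ with $\eta_{u,i}=-1$. The first sum is maximized at $y_u^+=M-q_u$. The second is affine in each $y_u^-\in[-q_u,q_u]$, so it is minimized at a point with $y_u^-=\pm q_u$ for all $u$. Hence
\begin{align*}
\Phi_\infty(B,\tilde K)=\sum_{\text{rungs }e}|\tilde K_e|
&+2w\sum_{uv\in E(Q)}(M-q_u)(M-q_v)\\
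&+2w\max_{x\in\{\pm1\}^{V(Q)}}\sum_{uv\in E(Q)}(-q_uq_vx_ux_v).
\end{align*}

The $q_u$ are independent binomial variables with parameters $M$ and $\theta$. The first two terms therefore have expectations $Mn\,\E\max\{\abs Y,R\}$ and $2wM^2(1-\theta)^2m$. The last term differs from $2w\theta^2M^2A(Q)$ by at most $2w\sum_{uv}\abs{q_uq_v-\theta^2M^2}$, and
\[
\E\abs{q_uq_v-\theta^2M^2}\le M\,\E\abs{q_u-\theta M}+M\,\E\abs{q_v-\theta M}\le M^{3/2}.
\]
This adds an error of at most $2wmM^{3/2}\le dwM^{3/2}n$ to that in~\eqref{eq:round}.
\qed
\end{proof}

\section{Identically Distributed Couplings}

We now return to a single law $\mu$. For a sample $J$ of $\mu$, let $\tau=\tanh(\beta J)$ if $\beta<\infty$ and $\tau=\sgn J$ if $\beta=\infty$. We use the conventions $\sgn0=0$ and $1/\infty=0$. The law $\mu$ is \emph{symmetric} if $J$ and $-J$ have the same distribution. The following is the general form of Theorem~\ref{thm:main}.

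\begin{theorem}\label{thm:general}
Let $\beta\in(0,\infty]$, and let $\mu$ be a non-symmetric law with $\E\abs J^3<\infty$ and
\[
\E\tau<\E\tau^2 .
\]
Then there are $\Delta$ and $\eps>0$ such that $\gap(\mu,\beta,\Delta,\eps)$ is NP-hard.
\end{theorem}

A Nishimori law is not symmetric. Conditioning on $\abs J$ shows that it satisfies
\[
\E\tau^2-\E\tau=\E\Big[\abs\tau\big(\abs\tau-\tanh(\bN\abs J)\big)\Big],
\]
which is positive for $\beta>\bN$. Thus Theorem~\ref{thm:general} implies Theorem~\ref{thm:main}. For a general law and $\beta=\infty$, the condition $\E\tau<\E\tau^2$ just says that $\Prob(J<0)>0$.

For the rest of the section, $\mu$ and $\beta$ satisfy the hypotheses of Theorem~\ref{thm:general}. In the first subsection we reduce the theorem to the existence of two gadgets, and in the second we construct them.

\subsection{Edge Gadget}

\begin{definition}[Edge gadget]
An {\rm edge gadget} is a graph $\Gamma$ with two non-adjacent terminals $s$ and $s'$. Given couplings $J$ on $\Gamma$, let $\Phi_\beta(\Gamma,J\mid x,y)$ be defined as $\Phi_\beta(\Gamma,J)$, with the sum or maximum restricted to $\sigma_s=x$ and $\sigma_{s'}=y$. This quantity is invariant under $(x,y)\mapsto(-x,-y)$, so it can be written uniquely as
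\[
\Phi_\beta(\Gamma,J\mid x,y)=C+Kxy .
\]
We call $C$ the {\rm offset} and $K$ the {\rm effective coupling} of the gadget.
\end{definition}

With i.i.d.\ couplings, $C$ and $K$ are random variables. They are integrable, since each is at most $\sum_e\abs{J_e}+\abs{V(\Gamma)}/\beta$ in absolute value.

\begin{lemma}\label{lem:substitute}
Let $G$ be obtained from a graph $B$ by replacing every edge $e$ with its own copy of an edge gadget, whose terminals are the endpoints of $e$. Let $C_e$ and $K_e$ be the offset and effective coupling of that copy. Then
\[
\Phi_\beta(G,J)=\sum_{e\in E(B)}C_e+\Phi_\beta(B,K).
\]
For $\beta<\infty$, the marginal on $V(B)$ of the Gibbs measure of $(G,J)$ is the Gibbs measure of $(B,K)$.
\end{lemma}

\begin{proof}
Fix the spins on $V(B)$. The interiors of different gadgets do not interact, so we can sum or maximize over each of them separately.
\qed
\end{proof}

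The key lemma provides the two laws required by Lemma~\ref{lem:reduction}.

\begin{lemma}\label{lem:gadgets}
Let $0<\delta\le\frac12$.
\begin{enumerate}[(1)]
\item For every $w_0\ge0$, there are $w>w_0$ and an edge gadget whose effective coupling $X$ satisfies $\E\abs{X-w}\le\delta w$.
\item For every $R>0$, there is an edge gadget whose effective coupling $Y$ satisfies $\Prob(\abs Y<R)\le\delta$ and $\Prob(Y<0)\ge\frac13$.
\end{enumerate}
\end{lemma}

\begin{proof}[of Theorem~\ref{thm:general}, assuming Lemma~\ref{lem:gadgets}]
Take $d$ and $\gamma$ from Theorem~\ref{thm:maxcut}. We make the following choices, none of which depends on the input.
\begin{enumerate}[(i)]
\item Choose $M$ and $\delta\le\frac12$ with $d(2\delta+M^{-1/2})\le\gamma/100$.
\item Choose the gadget of Lemma~\ref{lem:gadgets}(1) with $w>200/(\beta\gamma)$.
\item Choose the gadget of Lemma~\ref{lem:gadgets}(2) with $R=dMw$.
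\end{enumerate}
Put $\theta=\Prob(Y<0)\ge\frac13$ and $\lambda=2\theta^2wM^2\ge\frac29wM^2$.

Given an instance $(Q,k)$, let $G$ be obtained from $B=B_M(Q)$ by replacing each link with the first gadget and each rung with the second. The graph $G$ is simple, its degrees are bounded by a constant $\Delta$, and it has $N\le c_0n$ vertices for a constant $c_0$. Different gadgets have disjoint edge sets, so the effective couplings on $B$ are independent and Lemma~\ref{lem:reduction} applies to them.

Write $g=\lambda\gamma n$. By (i), the error in Lemma~\ref{lem:reduction} is at most $\gamma wM^2n/100\le g/20$. Since $B$ has $2Mn$ vertices, (ii) gives
\begin{equation}\label{eq:entropy}
0\le\Phi_\beta(B,K)-\Phi_\infty(B,K)\le\frac{2Mn}\beta\le\frac{\gamma wM^2n}{100}\le\frac g{20}.
\end{equation}
The expected sum of the offsets is a linear function of $n$ and $m$. By Lemma~\ref{lem:substitute}, there are therefore constants $c_1$ and $c_2$ such that
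\[
\abs{F_{\mu,\beta}(G)-\big(c_1n+c_2m+\lambda A(Q)\big)}\le\frac g{10}.
\]
With $T=c_1n+c_2m+\lambda k$, we obtain
\begin{equation}\label{eq:gap}
\begin{aligned}
A(Q)\ge k+\gamma n&\ \Longrightarrow\ F_{\mu,\beta}(G)\ge T+0.9g,\\
A(Q)\le k&\ \Longrightarrow\ F_{\mu,\beta}(G)\le T+0.1g .
\end{aligned}
\end{equation}
As $m,k\le dn$, fixed rational approximations of the constants suffice to compute a rational $t\in[T+0.1g,\,T+0.2g]$. The map $(Q,k)\mapsto(G,t)$ is then a polynomial-time reduction to $\gap(\mu,\beta,\Delta,\eps)$ with $\eps=0.7\lambda\gamma/c_0$.
\qed
\end{proof}

\subsection{The Construction}

For $L\ge2$ and $r\ge1$, let $\Theta(L,r)$ be the gadget made of $r$ internally disjoint paths of length $L$ between the terminals. Let $X_L$ be the effective coupling of one path, with couplings $J_1,\dots,J_L$. Effective couplings add in parallel, so that of $\Theta(L,r)$ is a sum of $r$ independent copies of $X_L$.

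\begin{proposition}\label{prop:path}
If $\beta<\infty$, then $X_L=\beta^{-1}\artanh(\tau_1\cdots\tau_L)$, where $\tau_i=\tanh(\beta J_i)$. If $\beta=\infty$, then $X_L=\min_i\abs{J_i}\cdot\prod_i\sgn J_i$. In both cases $\abs{X_L}\le\abs{J_1}$.
\end{proposition}

\begin{proof}
For $\beta<\infty$, use $e^{\beta J_i\sigma\sigma'}=\cosh(\beta J_i)(1+\tau_i\sigma\sigma')$. Summing over the interior spins leaves a weight proportional to $1+xy\,\tau_1\cdots\tau_L$, which gives the formula. For $\beta=\infty$, the best value with terminal spins $x,y$ is $\sum_i\abs{J_i}$ if $xy=\prod_i\sgn J_i$, and is smaller by $2\min_i\abs{J_i}$ otherwise. The bound on $\abs{X_L}$ follows from the formulas.
\qed
\end{proof}

For $\beta=\infty$ we use the right-continuous functions
\[
S(z)=\Prob(\abs J>z),\qquad D(z)=\Prob(J>z)-\Prob(J<-z),\qquad z\ge0 .
\]
In this case $X_L=\int_0^\infty\prod_i\big(\sgn J_i\cdot\mathbf 1_{\abs{J_i}>z}\big)\,dz$ and $\Prob(\abs{X_L}>z)=S(z)^L$. Hence
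\begin{equation}\label{eq:zerotemp}
\E X_L=\int_0^\infty D(z)^L\,dz,\qquad
\E\abs{X_L}^j=\int_0^\infty jz^{j-1}S(z)^L\,dz\quad(j\ge1).
\end{equation}

The next two propositions describe short and long paths. The first uses the assumption that $\mu$ is not symmetric, and the second uses $\E\tau<\E\tau^2$.

\begin{proposition}\label{prop:short}
$\E X_2>0$.
\end{proposition}

\begin{proof}
Let $\beta<\infty$. The partial sums of the power series of $\artanh(\tau_1\tau_2)$ are dominated by $\beta\abs{J_1}$, so
\[
\beta\,\E X_2=\sum_{j\ge0}\frac{(\E\tau^{2j+1})^2}{2j+1}.
\]
If this is zero, then the bounded variables $\tau$ and $-\tau$ have the same moments and hence the same law. This would make $\mu$ symmetric. For $\beta=\infty$, \eqref{eq:zerotemp} gives $\E X_2=\int D^2$. If this is zero, then $D$ vanishes identically by right-continuity, and again $\mu$ would be symmetric.
\qed
\end{proof}

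\begin{proposition}\label{prop:long}
At least one of the following holds.
\begin{enumerate}[(a)]
\item $\E X_L<0$ for some $L\ge2$.
\item As $L\to\infty$, the ratio $\E X_L/\Var X_L$ tends to $0$ and the ratio $\E\abs{X_L}^3/\Var X_L$ stays bounded.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to prove (b) with $\E X_L^2$ in place of $\Var X_L$. Indeed, $\abs{\E X_L}\le\E\abs J$, so $\E X_L=o(\E X_L^2)$ implies $\Var X_L=(1-o(1))\,\E X_L^2$.

\medskip\noindent{\bfseries Case} $\beta<\infty$.
Let $a_1=\E\tau$, $a_2=\E\tau^2$ and $a_3=\E\abs\tau^3$. Since $\abs\tau<1$ and $\tau$ is not almost surely zero, $0<a_3<a_2$. By convexity, $\artanh(cy)\le c\artanh y$ for $c\in[0,1]$ and $y\in[0,1)$. Thus
\[
\abs{X_L}\le\abs{J_1}\,\abs{\tau_2\cdots\tau_L}.
\]
The power series of $\artanh$ shows that $\abs{\artanh y}\ge\abs y$ and $\abs{\artanh y-y}\le y^2\abs{\artanh y}$. Applying these with $y=\tau_1\cdots\tau_L$, and using independence, we get
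\[
\abs{\beta\,\E X_L-a_1^L}\le\beta\,\E\abs J\,a_3^{L-1},\qquad
\E X_L^2\ge\frac{a_2^L}{\beta^2},\qquad
\E\abs{X_L}^3\le\E\abs J^3a_3^{L-1}.
\]
If $a_1\le-a_2$, then $\beta\,\E X_L\le-a_2^L+O(a_3^L)<0$ for large odd $L$, which is (a). Otherwise the hypothesis $a_1<a_2$ gives $\abs{a_1}<a_2$. Then both $\E X_L$ and $\E\abs{X_L}^3$ are $o(a_2^L)$, which proves (b).

\medskip\noindent{\bfseries Case} $\beta=\infty$.
The hypothesis says that $\Prob(J<0)>0$. If $\Prob(J>0)=0$, then $D=-S$, and $\E X_3<0$ by~\eqref{eq:zerotemp}. Otherwise
\[
b:=\max\{\Prob(J>0),\Prob(J<0)\}<S(0),
\]
and we can fix $z_0>0$ with $S(z_0)>b$. Since $\abs D\le\min\{b,S\}$ and $S$ is non-increasing, \eqref{eq:zerotemp} gives
\[
\abs{\E X_L}\le b^{L-1}\,\E\abs J,\qquad \E X_L^2\ge z_0^2S(z_0)^L .
\]
So $\E X_L=o(\E X_L^2)$. Splitting the integral for the third moment at $z_0$ gives
\[
\E\abs{X_L}^3\le\frac{3z_0}2\,\E X_L^2+S(z_0)^{L-1}\,\E\abs J^3
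\le\left(\frac{3z_0}2+\frac{\E\abs J^3}{z_0^2S(z_0)}\right)\E X_L^2 .
\]
This proves (b).
\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:gadgets}]
For (1), take $\Theta(2,r)$ and $w=r\,\E X_2$. Then $\E\abs{X-w}\le\sqrt{r\Var X_2}$. By Proposition~\ref{prop:short}, we have $w>w_0$ and $\sqrt{r\Var X_2}\le\delta w$ for large $r$.

For (2), suppose first that $\E X_L<0$ for some $L$. By the law of large numbers, the effective coupling $Y$ of $\Theta(L,r)$ satisfies $\Prob(Y\le-R)\ge1-\delta\ge\frac12$ for large $r$, as required.

Otherwise Proposition~\ref{prop:long}(b) holds. Write $v_L=\Var X_L$, and let $c$ be an upper bound on $\E\abs{X_L}^3/v_L$ for large $L$. Fix $\Lambda=\max\{64c,2R\}/\delta$, and let $Y$ be the effective coupling of $\Theta(L,r)$ with
\[
r=\lceil\Lambda^2/v_L\rceil .
\]
Its standard deviation $\rho=\sqrt{rv_L}$ satisfies $\Lambda\le\rho\le\sqrt{\Lambda^2+\E J^2}$. Moreover,
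\[
\frac{\abs{\E Y}}\rho=\frac{\abs{\E X_L}}{v_L}\cdot\rho\longrightarrow0\qquad(L\to\infty).
\]
Fix $L$ so large that this ratio is at most $\delta/8$. By the Berry--Esseen theorem, the distribution function of $(Y-\E Y)/\rho$ differs from that of a standard Gaussian $Z$ by at most
\[
\frac{\E\abs{X_L-\E X_L}^3}{v_L^{3/2}\sqrt r}\le\frac{8c}\rho\le\frac\delta8 .
\]
The density of $Z$ is less than $\frac12$, so the distribution functions of $Y/\rho$ and $Z$ differ by at most $\delta/4$. Therefore
\[
\Prob(\abs Y<R)\le\Prob(\abs Z\le R/\Lambda)+\frac\delta2\le\delta,
\qquad
\Prob(Y<0)\ge\frac12-\frac\delta4\ge\frac13 .
\]
This completes the proof of the lemma, and with it the proofs of Theorems~\ref{thm:general} and~\ref{thm:main}.
\qed
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH91}
W.~Aiello and J.~H{\aa}stad. Statistical zero-knowledge languages can be recognized in two rounds. \emph{J. Comput. Syst. Sci.} 42, 1991.

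\bibitem{ALMSS98}
S.~Arora, C.~Lund, R.~Motwani, M.~Sudan and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM} 45, 1998.

\bibitem{Bar82}
F.~Barahona. On the computational complexity of Ising spin glass models. \emph{J. Phys. A} 15, 1982.

\bibitem{BRS19}
H.~Bennett, D.~Reichman and I.~Shinkar. On percolation and NP-hardness. \emph{Random Struct. Algorithms} 54, 2019.

\bibitem{BHZ87}
R.~Boppana, J.~H{\aa}stad and S.~Zachos. Does co-NP have short interactive proofs? \emph{Inf. Process. Lett.} 25, 1987.

\bibitem{AMS22}
A.~El Alaoui, A.~Montanari and M.~Sellke. Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization. In \emph{FOCS}, 2022.

\bibitem{For87}
L.~Fortnow. The complexity of perfect zero-knowledge. In \emph{STOC}, 1987.

\bibitem{GSV16}
A.~Galanis, D.~\v{S}tefankovi\v{c} and E.~Vigoda. Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. \emph{Combin. Probab. Comput.} 25, 2016.

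\bibitem{GK21}
D.~Gamarnik and E.~K{\i}z{\i}lda\u{g}. Computing the partition function of the Sherrington--Kirkpatrick model is hard on average. \emph{Ann. Appl. Probab.} 31, 2021.

\bibitem{GJ08}
L.~A. Goldberg and M.~Jerrum. Inapproximability of the Tutte polynomial. \emph{Inf. Comput.} 206, 2008.

\bibitem{GSV99}
O.~Goldreich, A.~Sahai and S.~Vadhan. Can statistical zero knowledge be made non-interactive? or On the relationship of SZK and NISZK. In \emph{CRYPTO}, 1999.

\bibitem{HLPRW}
T.~Helmuth, H.~Lee, W.~Perkins, M.~Ravichandran and Q.~Wu. Approximation algorithms for the random-field Ising model. arXiv:2108.11889.

\bibitem{HS21}
B.~Huang and M.~Sellke. Tight Lipschitz hardness for optimizing mean field spin glasses. arXiv:2110.07847.

\bibitem{HPP25}
N.~Huang, W.~Perkins and A.~Potechin. Hardness of sampling for the anti-ferromagnetic Ising model on random graphs. In \emph{ITCS}, 2025.

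\bibitem{Iba99}
Y.~Iba. The Nishimori line and Bayesian statistics. \emph{J. Phys. A} 32, 1999.

\bibitem{JVW90}
F.~Jaeger, D.~Vertigan and D.~Welsh. On the computational complexity of the Jones and Tutte polynomials. \emph{Math. Proc. Cambridge Philos. Soc.} 108, 1990.

\bibitem{JS93}
M.~Jerrum and A.~Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.} 22, 1993.

\bibitem{LLZ14}
J.~Liu, P.~Lu and C.~Zhang. The complexity of ferromagnetic two-spin systems with external fields. In \emph{APPROX/RANDOM}, 2014.

\bibitem{MMV15}
K.~Makarychev, Y.~Makarychev and A.~Vijayaraghavan. Correlation clustering with noisy partial information. In \emph{COLT}, 2015.

\bibitem{Nis81}
H.~Nishimori. Internal energy, specific heat and correlation function of the bond-random Ising model. \emph{Prog. Theor. Phys.} 66, 1981.

\bibitem{Nis86}
H.~Nishimori. Geometry-induced phase transition in the $\pm J$ Ising model. \emph{J. Phys. Soc. Jpn.} 55, 1986.

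\bibitem{PY91}
C.~Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. Syst. Sci.} 43, 1991.

\bibitem{Pei26}
Y.~R. Pei. Vertical and reentrant ferromagnetic boundaries below the Nishimori point. arXiv:2609.37479, 2026.

\bibitem{SS14}
A.~Sly and N.~Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.} 42, 2014.

\end{thebibliography}

\appendix

\section{Hardness for Typical Disorder}\label{app:typical}

Here an algorithm receives $G$ together with the binary expansions of the couplings, of which it can read polynomially many digits. We call $\mu$ \emph{samplable} if a sample, truncated to $b$ binary places, can be generated in time polynomial in $b$ up to total variation distance $2^{-b}$. The $\pm J$ and Gaussian laws with rational parameters are samplable.

\begin{theorem}\label{thm:typical}
Let $\mu$ and $\beta$ satisfy the hypotheses of Theorem~\ref{thm:general}, and let $\mu$ be samplable. There are $\Delta$ and $\eps>0$ such that, unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time algorithm performs any one of the following tasks on all graphs of maximum degree at most $\Delta$. Probabilities are over both $J$ and the coins of the algorithm.
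\begin{enumerate}[(1)]
\item Output a number within $\eps N$ of $\Phi_\beta(G,J)$, with probability at least $\frac34$.
\item For $\beta=\infty$, output $\sigma$ with $H_J(\sigma)\ge\Phi_\infty(G,J)-\eps N$, with probability at least $\frac34$.
\item For $\beta<\infty$, output a sample whose total variation distance from the Gibbs measure, averaged over $J$, is at most $\frac14$.
\end{enumerate}
\end{theorem}

\begin{proof}
We keep the notation from the proof of Theorem~\ref{thm:general}, and now take $\eps=\lambda\gamma/(20c_0)$, so that $\eps N\le g/20$. Given $(Q,k)$, we build $G$, sample its couplings to the precision the algorithm needs, and run the algorithm. We claim that in each case we can compute a number within $g/10$ of $\Phi_\beta(G,J)$ with probability at least $\frac34-o(1)$.

For (1) this is immediate, and for (2) we evaluate $H_J(\sigma)$. For (3), let $\xi$ be the restriction of the output to $V(B)$, and let $\pi$ be the Gibbs measure of $(B,K)$. By Lemma~\ref{lem:substitute},
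\[
\sum_{e\in E(B)}C_e+H_K(\xi)=\Phi_\beta(G,J)+\frac1\beta\ln\pi(\xi).
\]
An exact sample $\xi$ from $\pi$ has $\pi(\xi)<e^{-2Mn}$ with probability at most $(2/e)^{2Mn}=o(1)$. So with probability at least $\frac34-o(1)$, the left-hand side is within $2Mn/\beta\le g/20$ of $\Phi_\beta(G,J)$, by~\eqref{eq:entropy}. It is a sum of $O(n)$ terms, each depending on one gadget of constant size, and each term is needed only to a fixed accuracy. The terms are Lipschitz in the couplings and in $1/\beta$, so a fixed rational approximation of $\beta$ is enough to compute them. This proves the claim.

The function $\Phi_\beta(G,J)$ is $1$-Lipschitz in each coupling. By the Efron--Stein inequality, its variance is at most $\abs{E(G)}\Var J=O(n)$. It is therefore within $g/10$ of $F_{\mu,\beta}(G)$ with probability $1-O(1/n)$. By~\eqref{eq:gap}, with probability at least $\frac34-o(1)$, our estimate is at least $T+0.7g$ on a yes-instance and at most $T+0.3g$ on a no-instance. This puts the problem of Theorem~\ref{thm:maxcut} in BPP, and $\mathrm{NP}\subseteq\mathrm{BPP}$ implies $\mathrm{NP}=\mathrm{RP}$.
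\qed
\end{proof}

The statement about noisy equations in the introduction is the case $\beta=\infty$ of the $\pm J$ model with $p=1-\eta$. After multiplying each variable by its planted value, the largest number of satisfiable equations is $(\abs E+\Phi_\infty(G,J))/2$. If $\eta$ is not efficiently computable, the sampling step needs polynomially many of its digits as advice, and the complexity assumption should be read as $\mathrm{NP}\not\subseteq\mathrm{P/poly}$.

\section{The $\beta=\bN$ Case}

We prove Theorem~\ref{thm:line} by a reduction to estimating the entropy of a samplable distribution.

\begin{theorem}[\cite{GSV99,For87,AH91}]\label{thm:ea}
The following promise problem is in $\mathrm{AM}\cap\mathrm{coAM}$. Given a Boolean circuit and an integer $h$, decide whether the Shannon entropy of its output on a uniformly random input is at least $h+1$ bits or at most $h-1$ bits.
\end{theorem}

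Indeed, the problem is in NISZK by~\cite{GSV99}, and statistical zero knowledge is contained in $\mathrm{AM}\cap\mathrm{coAM}$ by~\cite{For87,AH91}. Write $\beta=\bN$. We first replace $\mu$ by a law that a circuit can sample exactly.

\begin{lemma}\label{lem:dyadic}
For every $\zeta>0$, there is a Nishimori law $\nu$ with parameter $\beta$, finite support and dyadic rational probabilities, whose Wasserstein distance $W_1$ from $\mu$ is at most $\zeta$.
\end{lemma}

\begin{proof}
For $x\ge0$, let $f(x)=1/(1+e^{2\beta x})$, and let $\kappa_x$ be the law that puts mass $f(x)$ on $-x$ and the rest on $x$. Then $\mu$ is the mixture of the $\kappa_x$ with $x$ distributed as $\abs J$. For $x\le y$, couple the signs under $\kappa_x$ and $\kappa_y$ optimally. Since $\abs{f'(z)}\le2\beta e^{-2\beta z}$,
\begin{align*}
W_1(\kappa_x,\kappa_y)&\le(y-x)+2x\big(f(x)-f(y)\big)\\
&\le\big(1+4\beta xe^{-2\beta x}\big)(y-x)\le2(y-x).
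\end{align*}
The points $x>0$ at which $f(x)$ is dyadic are dense in $[0,\infty)$. As $\E\abs J<\infty$, the law of $\abs J$ is within $W_1$-distance $\zeta/2$ of a law with dyadic weights on finitely many such points. The corresponding mixture of the $\kappa_x$ is the required $\nu$.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:line}]
Take $\nu$ from Lemma~\ref{lem:dyadic} with $\zeta=\eps/(2\Delta)$. Since $\Phi_\beta$ is $1$-Lipschitz in each coupling,
\begin{equation}\label{eq:nu}
\abs{F_{\mu,\beta}(G)-F_{\nu,\beta}(G)}\le\abs E\,\zeta\le\eps N/4 .
\end{equation}
The Nishimori property says that $\nu_0(x)=\nu(x)e^{-\beta x}$ is an even function of $x$. Draw $J$ from $\nu^{E}$, draw $\xi\in\{\pm1\}^V$ uniformly and independently, and set $\hat J_{uv}=J_{uv}\xi_u\xi_v$. For every $y$ in the support of $\hat J$,
\[
\Prob(\hat J=y)=2^{-N}\sum_\xi\prod_{uv\in E}\nu(y_{uv}\xi_u\xi_v)
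=2^{-N}e^{\beta\Phi_\beta(G,y)}\prod_{e\in E}\nu_0(y_e).
\]
A change of variables $\sigma_u\mapsto\sigma_u\xi_u$ shows that $\Phi_\beta(G,\hat J)=\Phi_\beta(G,J)$. Put $y=\hat J$ and take logarithms and expectations. Writing $\Ent$ for entropy in nats and $\ell=\sum_x\nu(x)\ln\nu_0(x)$, where the sum is over the support of $\nu$, we get
\[
\beta F_{\nu,\beta}(G)=N\ln2-\ell\abs E-\Ent(\hat J).
\]

The vector $\hat J$, with each entry encoded by its index in the support of $\nu$, is the output of a circuit of size $O(N)$ on uniformly random bits. By~\eqref{eq:nu}, the two cases of $\gap(\mu,\beta,\Delta,\eps)$ correspond to values of $\Ent(\hat J)$ on opposite sides of an interval of length $\beta\eps N/2$. Replacing $G$ by a fixed number of disjoint copies and scaling $t$, we may assume that this length exceeds ten bits. We may also assume that $\abs t=O(N)$, since otherwise the answer is trivial. Fixed rational approximations of the constants then suffice to compute an integer $h$ at least one bit away from both ends of the interval.

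This reduces our problem to the complement of the one in Theorem~\ref{thm:ea}, so it lies in $\mathrm{AM}\cap\mathrm{coAM}$. If it were NP-hard, we would have $\mathrm{coNP}\subseteq\mathrm{AM}$, and the polynomial hierarchy would collapse~\cite{BHZ87}.
\qed
\end{proof}

\end{document}
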